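\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large Period doubling in minimizers of the Kohn--M\"uller energy\\[1mm] at low volume fraction}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Kohn--M\"uller model for twinned martensite next to rigid austenite. Its energy scaling law suggests that twins branch as they approach the interface. We determine the pattern that minimizers actually form when the volume fraction of one variant is below a fixed threshold. The minority phase consists of disjoint, almost straight needles, all of which reach the interface. Each gap between two needles is split, close to its middle and at an explicit distance from the interface, by the tip of one new needle. This repeats through infinitely many generations, and no other change of topology occurs. As a consequence we obtain the optimal prefactor in the scaling law. The proof rewrites the model as a branched transport problem with a leakage term and develops a regularity theory for that problem.
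\end{abstract}

\section{Introduction}
We study, for $\theta\in(0,1/2]$ and $\eps>0$, the minimizers of the Kohn--M\"uller energy
\begin{equation}\label{eq:I}
I_{\eps,\theta}(v):=\int_{(0,1)^2}|\partial_1v|^2\dd x+\eps|\partial_2\partial_2v|\big((0,1)\times[0,1)\big)
\end{equation}
in the class
\[
\mathcal B:=\{v\in W^{1,2}_{\rm loc}([0,1]\times\R):\ v\text{ is $1$-periodic in }x_2,\ \partial_2v\in\{-\theta,1-\theta\}\text{ a.e.},\ v(0,\cdot)=0\}.
\]
Minimizers exist by the direct method. For $\eps\le\theta^2$ their energy is of order $(\theta\eps)^{2/3}$, see \cite{KM92,KM94,Con06,Zwi14}. The upper bound comes from a test function in which the number of stripes doubles again and again as $x_1\to0$. A scaling law does not say whether minimizers resemble this test function. We prove that for small $\theta$ they do branch by period doubling, and we identify the pattern.

A \emph{needle} of length $\ell\in(0,1]$ is a set
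\[
\{0<x_1<\ell,\ f(x_1)<x_2<f(x_1)+w(x_1)\},
\]
where $f$ and $w$ are locally Lipschitz on $(0,\ell]$ and $w>0$ on $(0,\ell)$. If $\ell<1$ we require $w(\ell)=0$ and call $(\ell,f(\ell))$ the \emph{tip}. A \emph{gap} is a maximal interval of a vertical slice on which $\partial_2v=-\theta$. We write $1\pm\delta$ for a number in $[1-\delta,1+\delta]$, and set
\[
\ell_*(g):=\frac{\theta\,g^{3/2}}{4\sqrt{2\eps}},\qquad c_*:=\frac1{2-\sqrt2}.
\]

\begin{theorem}\label{th:main}
For every $\delta>0$ there are $\theta_0>0$ and $C>0$ such that, if $\theta\le\theta_0$ and $\eps\le\theta_0\theta^2$, every minimizer $v\in\mathcal B$ of $I_{\eps,\theta}$ has the following properties.
\begin{itemize}
\item[(i)] {\em Topology.} Up to a null set, $\{\partial_2v=1-\theta\}$ is a union of disjoint needles. For each $t>0$, only finitely many of them per period are longer than $t$.
\item[(ii)] {\em Period doubling.} The width $g$ of any gap at distance $x_1$ from the interface satisfies $x_1/5\le\ell_*(g)\le(1+\delta)x_1$. Followed towards the interface, every gap is split in two by the tip of exactly one needle. If $g$ is the width of the gap at that place, the needle has length $(1\pm\delta)\ell_*(g)$, and its tip is within $\delta g$ of the midpoint of the gap.
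\item[(iii)] {\em Coarsest spacing.} At $x_1=1$ all gaps have width $(1\pm\delta)(4\sqrt2-4)^{2/3}(\eps/\theta^2)^{1/3}$.
\item[(iv)] {\em Shape.} If $g_\pm$ are the widths of the gaps on the two sides of a needle, then almost everywhere
\[
|f'|+|w'|\le C\Big(\frac{\theta\eps}{x_1}\Big)^{1/3},\qquad \Big(\frac w{x_1}\Big)'=-(1\pm\delta)\,\theta\,\frac{g_-+g_+}{2x_1^2}.
\]
\end{itemize}
\end{theorem}

The threshold $\theta_0$ depends neither on $\eps$ nor on the distance from the interface. The theorem therefore describes all the infinitely many generations of the minimizers of one fixed functional. There are no islands of either phase, however small, and needles never split or merge. The structure also determines the energy.

\begin{theorem}\label{th:energy}
There are $\theta_0>0$ and $C>0$ such that for $\theta\le\theta_0$ and $\eps\le\theta_0\theta^2$,
\[
\left|\frac{\min_{\mathcal B}I_{\eps,\theta}}{3(c_*\theta\eps)^{2/3}}-1\right|\le C\Big(\theta+(\eps/\theta^2)^{2/3}\Big),\qquad 3c_*^{2/3}=4.285\dots
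\]
\end{theorem}

The functional \eqref{eq:I} was introduced in \cite{KM92,KM94} to explain the refinement of twins observed at austenite--martensite interfaces. The two values of $\partial_2v$ stand for two variants of martensite, the austenite occupies $\{x_1<0\}$, and $\eps$ is the energy of a twin boundary per unit length. A small volume fraction $\theta$ means that one variant is almost compatible with the austenite, as in alloys with low hysteresis \cite{ZJM09,Zwi14}.

Most results on this model and its relatives are scaling laws; see for example \cite{CZ16,CM26}. Concerning the minimizers themselves, Conti \cite{Con00} proved for $\theta=1/2$ local energy bounds and strong convergence of a subsequence of blow-ups at the interface. Conti, Diermeier, Koser and Zwicknagl \cite{CDKZ21} extended this to all volume fractions. These results do not determine the topology of the pattern or the blow-up limits. Giuliani and M\"uller \cite{GM12} proved periodicity of minimizers for soft austenite, in a regime without branching. For $\theta=1/2$, the computations of Dondl, Heeren and Rumpf \cite{DHR16} favor a pattern in which needles also form inside needles. One should thus not expect Theorem \ref{th:main} to hold for all $\theta$.

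Our starting point is the work of Conti, Diermeier and Zwicknagl \cite{CDZ17}. They replace the constraint on $\partial_2v$ by a penalization and show that, as $\theta\to0$ with $\eps\sim\theta^2$, the minority phase concentrates on horizontal jump sets. If one requires in their limit functional that the function be constant in $x_2$ between jumps, one obtains a branched transport energy. It is the planar analogue of the energy derived for type-I superconductors in \cite{CGOS18}. Goldman \cite{Gol20} showed that the optimal way for this energy to connect one Dirac mass to the Lebesgue measure is a dyadic tree. His theorem, whose proof has a computer-assisted step, is the source of the explicit constants above.

A limit theorem alone would not give Theorem \ref{th:main}. It describes finitely many generations, and it cannot see defects of small energy. We use instead a change of variables which turns \eqref{eq:I}, for every $\theta$, into Goldman's functional plus a term that allows mass to leak between branches at a high cost. We blow up at the coarsest scale at which the theorem fails and show that the limit is a forest of dyadic trees. The main work is then to exclude all small defects, including those near the tips. The key tool is a potential which is monotone in $x_1$ and plays the role of the landscape function of branched transport \cite{San07}.

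We obtain no explicit value for $\theta_0$, and we do not prove uniqueness or exact periodicity of the array of trees. We also do not treat the penalized functional of \cite{CDZ17}.

Section \ref{sec:notation} introduces the new variables and restates Theorem \ref{th:main} as Theorem \ref{th:flow}. Section \ref{sec:comp} identifies the blow-up limit. Section \ref{sec:reg} contains the regularity theory and completes the proof of Theorem \ref{th:flow}. In Section \ref{sec:back} we return to the original variables and prove Theorems \ref{th:main} and \ref{th:energy}.

\section{Notation and basic facts}\label{sec:notation}
We call $t:=x_1$ time, and set
\begin{equation}\label{eq:change}
\kappa:=\frac\theta{1-\theta},\quad h:=\Big(\frac{\theta^2(1-\theta)}{2\eps}\Big)^{1/3},\quad a:=h\Big(x_2+\frac v\theta\Big),\quad b:=h\Big(x_2-\frac v{1-\theta}\Big).
\end{equation}
For fixed $t$, the graph of $v(t,\cdot)$ becomes a monotone curve $\Gamma_t$ in the $(b,a)$-plane. We write it as $a=A(t,b)$ or $b=B(t,a)$. If the energy is finite, $\Gamma_t$ is for a.e.\ $t$ a staircase with finitely many steps per period. Its horizontal edges, the \emph{treads}, are the gaps. Its vertical edges, the \emph{risers}, are the intervals of minority phase. A tread has a length $m$, a midpoint $\bar b$ and a level $A$. A riser has a position $B$ and a height $j$.

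We put $V:=h\partial_1v/\theta$ on treads and $\lambda:=-h\partial_1v/(1-\theta)$ on risers. For a.e.\ $t$ these velocities are constant on each edge. Indeed, for a.e.\ pair $(x_2,x_2')$ the functions $a(\cdot,x_2)$ and $a(\cdot,x_2')$ are in $W^{1,2}$, so their derivatives agree a.e.\ where they coincide; the same holds for $b$. Differentiating the region below the graph of $v$ gives
\begin{equation}\label{eq:cont}
\frac{\dd}{\dd t}\int_{\{a<A(t,b)\}}g\dd a\dd b=\int_{\Gamma_t}g\,(V\dd b-\lambda\dd a)
\end{equation}
for all bounded Borel functions $g(b,a)$ with compact support. In particular
\begin{equation}\label{eq:marg}
\partial_tA=V-\sum_ij_i\lambda_i\delta_{B_i},\qquad \partial_tB+V\partial_aB=\lambda,
\end{equation}
where the sum runs over the risers. Conversely, either equation in \eqref{eq:marg} implies \eqref{eq:cont}, by the chain rule in $SBV$ \cite[Theorem 3.96]{AFP}.

A \emph{flow} is a function $A\in C([0,L];L^1_{\rm loc}(\R))$, nondecreasing in $b$, with $A(t,b+h)=A(t,b)+h$ and $A(0,b)=b$, which satisfies \eqref{eq:cont} and has finite energy
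\[
E(A):=\int_0^L\Big(\int_{\Gamma_t}\big(V^2\dd b+\kappa^{-1}\lambda^2\dd a\big)+N(t)\Big)\dd t .
\]
Here the inner integral extends over one period, and $N(t)$ is the number of treads per period. We have $h\dd x_2=(1-\theta)\dd b$ on treads and $h\dd x_2=\theta\dd a$ on risers. Hence, for $L=1$, flows correspond bijectively to functions $v\in\mathcal B$ of finite energy, and
\begin{equation}\label{eq:IE}
I_{\eps,\theta}(v)=2\eps E(A).
\end{equation}
No condition is imposed at $t=L$. The problem is invariant under the translations $(b,a)\mapsto(b+s,a+s)$. The scaling $(t,b,a)\mapsto(s^{3/2}t,sb,sa)$ multiplies $E$ by $s^{3/2}$ and leaves $\kappa$ unchanged.

For a bounded open interval $U$, we let $N_U(t)$ be the number of treads meeting $U$. On a given time interval, $K_U$ is the integral of $V^2\dd b+\kappa^{-1}\lambda^2\dd a$ over $\{b\in U\}$, and $E_U:=K_U+\int N_U\dd t$. A \emph{pure flow} on $(0,T)\times U$ is a bounded function $A$ with $\partial_tA\in L^2$ and $A(0,b)=b$, not necessarily monotone. For pure flows, $K_U:=\iint|\partial_tA|^2$ and $N_U(t)$ is the number of essential values of $A(t,\cdot)$ on $U$.

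We use two ways of constructing competitors. Local modifications are always repeated periodically.

\begin{lemma}[Deformation]\label{lem:def}
Let $\Phi_t,\Psi_t$ be smooth nondecreasing maps which differ from the identity by $h$-periodic functions and depend on $t$ in a $W^{1,2}$ way, with $\Phi_0=\Psi_0$. The images of the curves $\Gamma_t$ of a flow under $(b,a)\mapsto(\Phi_t(b),\Psi_t(a))$ define a flow. Its number of treads is not larger, and the first term of its energy is at most
\begin{equation}\label{eq:def}
\int_0^L\!\!\int_{\Gamma_t}\Phi_t'(\partial_t\Psi_t+\Psi_t'V)^2\dd b+\kappa^{-1}\Psi_t'(\partial_t\Phi_t+\Phi_t'\lambda)^2\dd a\dd t .
\end{equation}
\end{lemma}
\begin{proof}
For diffeomorphisms, change variables in \eqref{eq:cont}. In general, replace the maps by convex combinations with the identity and use lower semicontinuity.
\end{proof}

\begin{lemma}[Exchange]\label{lem:ex}
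Let $A$ be a flow, $|U|<h$ and $T\le L$. Let $\tilde A$ be a pure flow on $(0,T)\times U$, with $\tilde A(T,\cdot)=A(T,\cdot)$ unless $T=L$. Then, on $(0,T)$,
\[
E_U(A)\le E_U(\tilde A)+\int_0^Ts(t)\dd t+E(A)-\min E .
\]
Here $s(t)\le2$ counts the endpoints of $U$ that lie inside a tread of $A(t,\cdot)$ whose level is not a value of $\tilde A(t,\cdot)$.
\end{lemma}
\begin{proof}
Let $F(t,a):=|\{b\in U:A(t,b)<a\}|$, and define $\tilde F$ likewise. By \eqref{eq:cont}, $\partial_tF+V\partial_aF=\chi_U(B)\lambda$. Also $\partial_t\tilde F+\tilde V\partial_a\tilde F=0$, where $\tilde V$ is the average of $\partial_t\tilde A$ over a level set. The function
\[
B(t,a)+\sum_{k\in\mathbb Z}(\tilde F-F)(t,a+kh)
\]
is nondecreasing in $a$. Adding the equations shows that it defines a flow, which we continue by $A$ for $t>T$. In passing from $A$ to this flow, the first term of the energy grows by at most $K_U(\tilde A)-K_U(A)$. The number of treads grows by at most $N_U(\tilde A)-N_U(A)+s$.
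\end{proof}

A nondecreasing pure flow is \emph{dyadic} if every tread moves with velocity $(A-\bar b)/t$, and splits at its midpoint exactly when $t$ decreases through $m^{3/2}/4$.

\begin{theorem}[Goldman]\label{th:gol}
Let $U$ have length $m$ and midpoint $\bar b$. Every pure flow on $(0,T)\times U$ with $A(T,\cdot)\equiv X$ satisfies
\[
E_U(A)\ge G(T,U,X):=c_*m^{3/2}+T+\frac mT(X-\bar b)^2 .
\]
If $m^{3/2}\le4T$, equality holds for exactly one nondecreasing pure flow, and this flow is dyadic.
\end{theorem}
For $m^{3/2}\le4T$ this is \cite[Theorem 1.1 and Corollary 1.2]{Gol20}, applied to the image of the Lebesgue measure on $U$ under $A(t,\cdot)$, with time reversed. For smaller $T$, subtract $t(X-\bar b)/T$ from $A$ and extend the result constantly up to time $m^{3/4\cdot2}/4$. We call the optimal flow a \emph{tree}.

Let $\delta\in(0,10^{-2}]$ and $M\ge1$. A flow is \emph{$(\delta,M)$-dyadic} on $[t_0,L]$ if the following holds for these times.
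\begin{itemize}
\item[(a)] Every $\Gamma_t$ is a staircase. The risers move along disjoint Lipschitz graphs $b=B_i(t)$, finitely many per period. Each is defined on $[t_0,L]$ or on some $[t_0,\tau_i)$. In the second case we say that the riser is \emph{born} at $\tau_i$.
\item[(b)] Every tread has $t\le m^{3/2}\le(4+\delta)t$. A riser born at $\tau$ starts within $\delta m$ of the midpoint of a tread with $|m^{3/2}/\tau-4|\le\delta$. At $t=L$ all treads have $|m^{3/2}/L-2/c_*|\le\delta$.
\item[(c)] $|A-b|\le5t^{2/3}$, and almost everywhere $|V-(A-\bar b)/t|\le\delta t^{-1/3}$ and $|\lambda|\le M\kappa t^{-1/3}$.
\end{itemize}
These conditions are local and scale invariant. For a riser between treads of lengths $m_\pm$, they imply
\begin{equation}\label{eq:j}
\frac{\dd}{\dd t}\frac jt=-(1\pm2\delta)\frac{m_-+m_+}{2t^2}.
\end{equation}

\begin{theorem}\label{th:flow}
For every $\delta\in(0,10^{-2}]$ there is $M$ such that, if $L=1$, $\kappa\le M^{-2}$ and $h\ge M$, every minimizer of $E$ is $(\delta,M)$-dyadic on $[t_0,1]$ for all $t_0>0$.
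\end{theorem}

\section{Compactness and the limit pattern}\label{sec:comp}
Suppose that Theorem \ref{th:flow} fails for some $\delta$. For every $n$ there are then a minimizer with $\kappa_n\le n^{-2}$ and $h_n\ge n$, and a least integer $k_n\ge0$ such that this minimizer is not $(\delta,n)$-dyadic on $[2^{-k_n-1},1]$. After scaling and translating we obtain minimizers $A^n$, with $L_n=2^{k_n}$ and period at least $n$, for which
\begin{equation}\label{eq:fail}
\text{(a)--(c), with $M=n$, fail somewhere in }[1/2,1]\times[-1,1].
\end{equation}
Along a subsequence, one of two cases occurs:
\begin{itemize}
\item[(I)] $L_n=L$ is constant;
\item[(II)] $L_n\to\infty$, and $A^n$ is $(\delta,n)$-dyadic on $[1,L_n]$.
\end{itemize}
In case (I) we set $T:=L$. In case (II), $T\ge1$ is arbitrary. Constants may depend on $T$ and on the sequence, but not on $n$.

\begin{proposition}\label{prop:limit}
A subsequence converges in $C([0,T];L^1_{\rm loc}(\R))$ to a dyadic pure flow $A$. Moreover $V^n\rightharpoonup\partial_tA$ in $L^2_{\rm loc}$, and $N_U(A^n)\to N_U(A)$ in $L^1(0,T)$ whenever $A$ has no riser at the endpoints of $U$. The limit satisfies $|A-b|\le4t^{2/3}$, and its treads have $2t/c_*\le m^{3/2}\le4t$. In case (I), $m^{3/2}=2L/c_*$ at $t=L$.
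\end{proposition}

\begin{proof}
{\em Step 1: Local bounds.} Let $|U|=1$. In case (I) we apply Lemma \ref{lem:ex} with the tree on $U$ that ends at the midpoint of $U$. In case (II), $U$ meets at most two treads of $A^n(T,\cdot)$, and we use one tree for each piece. In both cases, on $(0,T)$,
\begin{equation}\label{eq:loc}
E_U(A^n)\le C .
\end{equation}
The quantity $D_n:=\sup_{t\le T}\|A^n(t,b)-b\|_{L^\infty}$ is finite by periodicity. The risers in $U$ have total height at most $1+2D_n$. Thus \eqref{eq:marg} and \eqref{eq:loc} give
\[
\|A^n(t,\cdot)-A^n(t',\cdot)\|_{L^1(U)}\le C\big(1+\sqrt{\kappa_n(1+D_n)}\big)|t-t'|^{1/2}.
\]
Taking $t'=0$ and using monotonicity in $b$, we find $D_n\le C+C\sqrt{\kappa_n(1+D_n)}$, so $D_n\le C$. Hence a subsequence converges as stated. The singular part of $\partial_tA^n$ has local mass $O(\sqrt{\kappa_n})$. So $A$ is a nondecreasing pure flow and $V^n\rightharpoonup\partial_tA$. Both $K_U$ and $N_U(t)$ are lower semicontinuous under this convergence.

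{\em Step 2: Minimality of the limit.} Let $\tilde A$ be a pure flow of locally finite energy which equals $A$ for large $|b|$, and in case (II) also at $t=T$. We show that $E_U(A)\le E_U(\tilde A)$ for large $U=(b_1,b_2)$.

By Fubini's theorem we can choose $b_1,b_2$ such that $X_i:=A(\cdot,b_i)\in W^{1,2}$ and $b_i$ lies inside a tread of $A(t,\cdot)$ for a.e.\ $t$. Then $A^n(t,b_i)\to X_i(t)$ for a.e.\ $t$. We may assume $X_2-X_1\ge2$.

For small $\eta>0$, let $\psi$ be smooth with $\psi(s)=s$ for $|s|\le\eta$, $\psi(s)=0$ for $|s|\ge\sqrt\eta$, $|\psi|\le2\eta$ and $-C\sqrt\eta\le\psi'\le1$. For small $r>0$, let $\zeta\in C_c^\infty((0,T);[0,1])$ equal $1$ on $[r,T-r]$. Let $\hat A^n$ be the deformation of $A^n$ by $\Phi=\id$ and
\[
\Psi_t(a):=a-\zeta(t)\sum_{i=1,2}\psi(a-X_i(t)).
\]
Put $p_i^n:=\zeta\,(\psi')_+(A^n-X_i)\in[0,1]$. Near the level $X_i$, the new velocity is $(1-p_i^n)V^n+p_i^n\dot X_i$, up to an error of order $\sqrt\eta$ in $L^2$. By \eqref{eq:def} and convexity,
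\[
E(\hat A^n)-E(A^n)\le\sum_i\iint p_i^n\big(\dot X_i^2-(V^n)^2\big)\dd b\dd t+C_r\sqrt\eta .
\]
Let $n\to\infty$ and then $\eta\to0$. The limit superior of the right side is at most
\[
\sum_i\iint_{\{A=X_i\}}\zeta\,(\dot X_i^2-|\partial_tA|^2)\dd b\dd t=0 .
\]
So $\hat A^n$ is almost minimizing.

In case (I) we apply Lemma \ref{lem:ex} to $\hat A^n$ and $\tilde A$. In case (II) we first replace $\tilde A$ on $(T-r,T)$ by the linear interpolation between $\tilde A(T-r,\cdot)$ and $A^n(T,\cdot)$. As $n\to\infty$, this increases the energy by at most $CrN_U(\tilde A)(T-r)$, which tends to zero along a suitable sequence $r\to0$. We have $s(t)=0$ whenever $r<t<T-r$ and $|A^n(t,b_i)-X_i(t)|\le\eta$ for $i=1,2$. A diagonal choice of $r$ and $\eta$ therefore gives $\hat A^n\to A$ and
\[
E_U(A)\le\liminf_nE_U(\hat A^n)\le\limsup_nE_U(\hat A^n)\le E_U(\tilde A).
\]
For $\tilde A=A$ these are equalities. Since $\hat A^n=A^n$ away from $b_1$ and $b_2$, lower semicontinuity of each term yields the stated convergence of the number of treads.

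{\em Step 3: Risers persist.} This step is a variant of the no-loop argument in \cite{CGOS18,Gol20}. Let $0<t_1<t_2$, and let $A(t_1,\cdot)$ and $A(t_2,\cdot)$ be constant on $U$. In case (I) we also allow $t_2=L$, with no condition at $t_2$. For $b'\in U$, replace $A(t,b)$ by $A(t,b')$ on $(t_1,t_2)\times U$. This does not increase the number of values. By Step 2:
\begin{itemize}
\item $\int_{t_1}^{t_2}|\partial_tA(t,b)|^2\dd t$ is a.e.\ constant on $U$;
\item for a.e.\ $b'$, the replacement leaves the number of values unchanged for a.e.\ $t$.
\end{itemize}
The second fact gives $N_U\le3$ on $(t_1,t_2)$. We apply this with times at which $A$ is a step function, and with the intervals of the common refinement. It follows, by lower semicontinuity, that $A(t,\cdot)$ is a step function for every $t>0$. By the first fact, the functions $A(\cdot,b\pm)$ are continuous for $t>0$.

Suppose now that the jump at some $b_0$ is positive on $(t_1,t_2)$ and vanishes at $t_1>0$. Suppose also that it vanishes at $t_2$, or that $t_2=L$ in case (I). Let $U=(\alpha,\beta)\ni b_0$ be the largest interval to which the argument above applies. Then $\beta$ is a riser at $t_1$ or at $t_2$, and hence on a subinterval of $(t_1,t_2)$. During that subinterval, the replacement with $b'\in(\alpha,b_0)$ removes the values taken on $(b_0,\beta)$. This is a contradiction.

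So a riser that is present at some time is present at all smaller positive times. The only possible exception is a riser in case (II) that is present for all large $t$.

{\em Step 4: The exceptional riser.} Consider case (II). For $t\ge1$, the properties (a), (b), the first bound in (c) and \eqref{eq:j} pass to the limit. Since treads have length at least $t^{2/3}$, there is at most one exceptional riser, say at $b=0$. Suppose that it vanishes at $t_1\in(0,1)$ and is present for $t>t_1$.

By (b), the tread on either side of $0$ can violate $m^{3/2}\le4t$ only between a birth time $\tau$ and $(1+\delta)\tau$. Successive such birth times differ by a factor larger than $2$. So we can choose a large $T$ at which both adjacent treads $(-p,0)$ and $(0,q)$ have $m^{3/2}\le4T$. Let $X_\pm$ be their levels at time $T$. Their lengths are nondecreasing in $t$. Integrating \eqref{eq:j} over $(T,\infty)$ thus gives $X_+-X_-\ge(p+q)/3$. Define, for $y\in(-p,q)$,
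\[
\mathcal G(y):=G(T,(-p,y),X_-)+G(T,(y,q),X_+).
\]
Using $m(X-\bar b)^2=\int_U(X-b)^2\dd b-m^3/12$, we compute
\[
\mathcal G''(y)=\frac{2(X_+-X_-)}T-\frac{p+q}{2T}+\frac{3c_*}4\big((p+y)^{-1/2}+(q-y)^{-1/2}\big)>0 .
\]
The risers at $-p$ and $q$ persist. Comparison with two trees therefore gives $E_{(-p,q)}(A)\le\mathcal G(0)$.

Let $(\alpha,\beta)\ni0$ be the tread at time $t_1$. By Step 3, for $t>t_1$ it contains no riser other than $0$. Hence $-p<\alpha<0<\beta<q$ if $T$ is large. For $y\in[\alpha,\beta]$, define $A^y$ by changing $A$, for $t>t_1$, to $A(t,0-)$ on $(\alpha,y)$ and to $A(t,0+)$ on $(y,\beta)$. Then $K_{(-p,q)}(A^y)$ is affine in $y$, and $A^y$ has no more values than $A=A^0$. For $y\in\{\alpha,\beta\}$, the flow $A^y$ has a riser at $y$ at all times in $(0,T]$. So its energy is at least $\mathcal G(y)$, by Theorem \ref{th:gol}. It follows that
\[
E_{(-p,q)}(A)\ge\frac{\beta\,\mathcal G(\alpha)-\alpha\,\mathcal G(\beta)}{\beta-\alpha}>\mathcal G(0),
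\]
a contradiction.

{\em Step 5: Identification.} Now all risers persist. By Step 2 and Theorem \ref{th:gol}, every tread with $m^{3/2}\le4t$ evolves as a tree for smaller times. In case (II), each tread descends from such treads at arbitrarily large times, so $A$ is dyadic.

In case (I), let $\gamma(m):=c_*m^{1/2}+L/m$. This function is minimal exactly at $m_*=(2L/c_*)^{2/3}$. Let $U$ be an interval of length $R$ composed of treads at time $L$. We compare with $\lceil R/m_*\rceil$ equal trees and obtain, summing over these treads,
\[
\sum m\Big(\gamma(m)+\frac{(A(L,\bar b)-\bar b)^2}L\Big)\le E_U(A)\le R\gamma(m_*)+O(1/R).
\]
Letting $R\to\infty$ shows that all treads at time $L$ have length $m_*$ and level $\bar b$. As $2/c_*<\sqrt2<4$, the flow is dyadic also in this case, and the bounds on $m$ hold.

Finally, when a tread of length $m$ splits, the velocity changes by $m^{-1/2}$. The velocity of the oldest ancestor of a tread is zero in case (I). In case (II), the velocity of its ancestor at time $T$ is $O(T^{-1/3})$. Summing over the ancestors gives $|\partial_tA|\le(1+\sqrt2)m^{-1/2}$. Hence $|A-b|\le t|\partial_tA|+m/2\le4t^{2/3}$.
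\end{proof}

\section{Regularity}\label{sec:reg}
We now show that $A^n$ has exactly the topology of its limit. This contradicts \eqref{eq:fail} and proves Theorem \ref{th:flow}.

\begin{proposition}\label{prop:reg}
On every compact set of points $(t,b)$ with $t>0$, and $t\le L$ in case (I), the flows $A^n$ satisfy (a)--(c) with $M=n$ for large $n$.
\end{proposition}
\begin{proof}
The limit has finitely many births near the compact set. Proposition \ref{prop:away} below treats each of its treads away from these births, and Proposition \ref{prop:tip} treats a neighborhood of each birth. Together they show that the risers of $A^n$ correspond one-to-one to those of $A$. Their positions and birth times converge, and their speeds are at most $C\kappa_n$. This gives (a), and (b) follows from Proposition \ref{prop:limit}.

By \eqref{eq:mom} below, the velocity of each tread of $A^n$ varies by $O(\kappa_n)$ during its lifetime. Weak convergence of the velocities therefore implies uniform convergence, tread by tread. The levels converge as well, and (c) follows.
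\end{proof}

\subsection{A monotone potential}
Let $A$ be any minimizer. In \eqref{eq:def} take $\Psi=\id$ and $\Phi_t=\id+s\xi(t,\cdot)$, with $\xi$ smooth and compactly supported. The derivative at $s=0$ vanishes:
\[
\int_0^L\!\!\int_{\Gamma_t}\partial_b\xi\,\Big(V^2\dd b+\frac2\kappa\lambda^2\dd a\Big)+\partial_t\xi\,\frac2\kappa\lambda\dd a\dd t=0 .
\]
Hence there is $Z\in BV_{\rm loc}((0,L)\times\R)$ with
\begin{equation}\label{eq:Z}
\partial_bZ=\frac2\kappa\sum_ij_i\lambda_i\delta_{B_i},\qquad-\partial_tZ=V^2+\frac2\kappa\sum_ij_i\lambda_i^2\delta_{B_i}.
\end{equation}
In particular $Z$ is nonincreasing in $t$, and by \eqref{eq:marg}
\begin{equation}\label{eq:AZ}
\partial_tA=V-\frac\kappa2\partial_bZ,\qquad\int_t^{t'}V^2(s,b)\dd s\le Z(t,b)-Z(t',b).
\end{equation}
Almost every $t$ is \emph{regular}: $\Gamma_t$ is a staircase, and $Z(t,\cdot)$ is constant on treads, with jump $2j\lambda/\kappa$ at each riser. We say that $\Lambda$ \emph{controls} a box $S\times W$ if
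\begin{equation}\label{eq:control}
\int_S(N_J-2)_+\dd t\le\Lambda|J|\quad\text{for all intervals }J\subset W,\qquad\osc_{S\times W}Z\le\Lambda .
\end{equation}

\begin{lemma}\label{lem:collapse}
Let $|W|\le1/10$. There is $\Lambda$ which controls $(0,T)\times W$ for $A^n$, for all large $n$.
\end{lemma}
\begin{proof}
Given $J\subset W$, choose a smooth $\varphi$, supported within distance $2$ of $J$, with
\[
\varphi'=-1\text{ on }J,\qquad-1\le\varphi'\le C|J|,\qquad|\varphi|\le C|J| .
\]
In case (II) we also require $\varphi=0$ at the risers of $A^n(T,\cdot)$. This is possible because the treads have length at least $1$, so the negative part of $\varphi'$ can be compensated within each tread.

On $(0,T)$, deform $A^n$ by $\Phi:=\id+\varphi$ and $\Psi_t:=\id+(1-t/T)\varphi$. In case (II) the state at time $T$ is unchanged. The deformation removes the energy $K_J$ and all treads contained in $J$. By \eqref{eq:def}, \eqref{eq:loc} and $D_n\le C$, the remaining energy grows by at most $C|J|$. Minimality gives
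\begin{equation}\label{eq:collapse}
K_J+\int_0^T(N_J-2)_+\dd t\le C|J| .
\end{equation}
By \eqref{eq:Z}, the oscillation of $Z(\cdot,b)$ on $(0,T)$ is then at most $2C$ for a.e.\ $b\in W$.

It remains to bound the oscillation in $b$ at one time. Let $\varphi$ be any smooth function supported near $W$. Take the first variation along $\Phi_t=\id+s\zeta(t)\varphi$ and $\Psi_t=\id+s(1-t/T)_+\varphi$, where $\zeta(0)=1$ and $\zeta$ approximates $\chi_{(0,t')}$. For a.e.\ $t'<T$ this gives
\[
\Big|\int\varphi\,\partial_bZ(t',\cdot)\Big|\le C\|\varphi\|_{C^1}.
\]
By Proposition \ref{prop:limit} we can choose a regular $t'$ at which $A^n$ has as many risers near $W$ as the limit, and they are close to those of the limit. These risers are uniformly separated, so each jump of $Z(t',\cdot)$ in $W$ is bounded.
\end{proof}

\subsection{Walls}
The next lemma shows that a large jump of $A$ is carried by a single riser at \emph{every} time. We go down through dyadic scales in $b$. At each scale the possible loss of height is proportional to the decrease of $Z$, so the losses can be summed.

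\begin{lemma}\label{lem:wall}
For every $C_0\ge2$ there is $\eta>0$ with the following property. Let $A$ be a minimizer with $\kappa\le\eta$, let $0<\rho\le1$, and put
\[
S=(t^*-\rho/C_0,\,t^*),\qquad W=(\hat b-1/C_0,\,\hat b+1/C_0).
\]
Assume that $\Lambda:=C_0\rho$ controls $S\times W$. Assume further that $X_\pm$ are $C_0$-Lipschitz functions with $X_+-X_-\ge\rho/C_0$ and
\begin{equation}\label{eq:close}
\int_W|A(t,b)-X_{\mathrm{sgn}(b-\hat b)}(t)|\dd b\le\eta\rho\qquad\text{for }t\in S .
\end{equation}
Then $\Gamma_{t^*}$ has a riser in $W$ which covers the middle half of $(X_-(t^*),X_+(t^*))$.
\end{lemma}
\begin{proof}
Set
\[
d_k:=2^{-k}d_0,\quad S_k:=(t^*-16\Lambda d_k,\,t^*-8\Lambda d_k),\quad\omega:=14\Lambda\sqrt{d_0}+64\kappa\Lambda^2 .
\]
We choose first $d_0$ and then $\eta$ so small, depending on $C_0$, that $2d_0<1/C_0$ and
\begin{equation}\label{eq:small}
\omega+\eta\rho/d_0+16C_0\Lambda d_0\le\rho/(10C_0).
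\end{equation}
We construct regular times $t_k\in S_k$ and points $b_k$ such that, at time $t_k$, the only riser in $J_k:=(b_k-d_k,b_k+d_k)$ is at $b_k$. Let $A_k^\pm$ and $Z_k^\pm$ denote the values of $A$ and $Z$ on its two sides. We shall maintain
\begin{equation}\label{eq:ind}
|A_k^\pm-A_0^\pm|\le4\Lambda\sum_{i<k}\sqrt{d_i}+64\kappa\Lambda(Z_0^\pm-Z_k^\pm)\le\omega .
\end{equation}

By \eqref{eq:control} there is a regular $t_0\in S_0$ with at most one riser in $(\hat b-2d_0,\hat b+2d_0)$. By \eqref{eq:close} there is exactly one, at a point $b_0$ with $|b_0-\hat b|\le d_0$, and $|A_0^\pm-X_\pm(t_0)|\le\eta\rho/d_0$. In particular $A_0^+-A_0^->4\omega$.

Let $t_k$ and $b_k$ be given. Since $|S_{k+1}|>\Lambda|J_k|$, there is a regular $t_{k+1}\in S_{k+1}$ with at most one riser in $J_k$. Let $\chi$ be a tent function of integral one, supported on an interval $J\subset J_k$ of length $d_k/4$. Then $\|\chi'\|_{L^1}=16/d_k$ and $0<t_{k+1}-t_k\le16\Lambda d_k$. So \eqref{eq:AZ} gives
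\begin{equation}\label{eq:tent}
\Big|\int\chi\,\big(A(t_{k+1},\cdot)-A(t_k,\cdot)\big)\dd b\Big|\le4\Lambda\sqrt{d_k}+64\kappa\Lambda\osc_{(t_k,t_{k+1})\times J}Z\le\omega .
\end{equation}

We first use the two intervals $J$ adjacent to $b_k$. Since $A_k^+-A_k^->2\omega$, the two averages are still different at time $t_{k+1}$. So there is a riser at some $b_{k+1}$ with $|b_{k+1}-b_k|<d_k/4$, and $J_{k+1}\subset J_k$.

Next we use $J=(b_k+d_k/2,\,b_k+3d_k/4)$. On this interval $A$ and $Z$ are constant at both times. As $Z$ is monotone in $t$, the oscillation in \eqref{eq:tent} is at most $Z_k^+-Z_{k+1}^+$. Thus
\[
|A_{k+1}^+-A_k^+|\le4\Lambda\sqrt{d_k}+64\kappa\Lambda(Z_k^+-Z_{k+1}^+).
\]
The same holds on the left, and \eqref{eq:ind} follows for $k+1$.

By \eqref{eq:ind}, $A(t_k,\cdot)$ takes no value in $(A_0^-+\omega,A_0^+-\omega)$. Letting $k\to\infty$, we see that $A(t^*,\cdot)$ jumps over this interval at $\lim b_k$. By \eqref{eq:small}, the interval contains the required middle half.
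\end{proof}

Suppose that the assumptions hold for all $t^*$ in some time interval. Locally in time, the riser then crosses a fixed band of levels which contains no tread. By \eqref{eq:cont}, its position is a $W^{1,2}$ function with derivative $\lambda$. By \eqref{eq:Z},
\begin{equation}\label{eq:speed}
|\lambda|\le\frac{\kappa\Lambda}{2j}\le C_0^2\kappa .
\end{equation}
We call such a riser a \emph{wall}.

\subsection{Chambers}
A \emph{chamber} with constant $C_0$ consists of a time interval $S$ and two levels with $0<a_+-a_-\le C_0$, such that no tread comes close to $a_\pm$ during $S$. In addition, the positions $B_\pm(t):=B(t,a_\pm)$ are required to satisfy
\[
|\dot B_\pm|\le C_0\kappa,\qquad1/C_0\le B_+-B_-\le C_0,\qquad\int_S\int_{B_-}^{B_+}V^2\dd b\dd t\le C_0|S| .
\]
Let $\nu(t)\in\N\cup\{\infty\}$ be the number of treads between $a_-$ and $a_+$, with $\nu(t)=\infty$ if this part of $\Gamma_t$ is not a finite staircase.

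For a minimizer, we vary by $\Psi_t=\id+s\xi(t)\chi$. Here $\chi=1$ on the levels of these treads, and $\chi$ drops to zero within the empty bands around $a_\pm$. This gives
\begin{equation}\label{eq:mom}
\frac{\dd}{\dd t}\int_{B_-}^{B_+}V\dd b=\frac{\dot B_-^2-\dot B_+^2}{2\kappa}.
\end{equation}
The identity uses only the empty bands. In a chamber with $|S|\le1$, it implies $|\int_{B_-}^{B_+}V\dd b|\le C$.

\begin{lemma}\label{lem:chamber}
Consider a chamber of a minimizer, with $|S|\le1$ and $h>C_0$. The constants below depend only on $C_0$.
\begin{itemize}
\item[(i)] Let $t'<t''$ in $S$, with $\nu(t'')=1$ and $\nu(t')=k\in\{1,2\}$. If $k=2$, assume that the position $b_*$ of the inner riser at time $t'$ lies in $(B_-(t),B_+(t))$ for all $t\in[t',t'']$. Let $u$ be the slope of the chord from the level at $t'$ to the level at $t''$. If $k=2$, $u=u(b)$ takes one value $u_\pm$ on each side of $b_*$. Then
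\[
\int_{t'}^{t''}\Big(\int_{B_-}^{B_+}(V-u)^2\dd b+\frac1{2\kappa}\int_{a_-}^{a_+}\lambda^2\dd a+\nu-k\Big)\dd t\le C\kappa(1+\|u\|_\infty^2)(t''-t').
\]
\item[(ii)] If $\kappa$ is small, then $\{t\in S:\nu(t)=1\}$ is a relatively closed interval. If it is not empty and $L\in S$, it contains $L$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Between the levels $a_\pm$ we keep the two walls and let the treads follow the chords. If $k=2$, the inner riser stays at $b_*$. Write $\tau:=t''-t'$ and $Q:=\kappa^{-1}\int_{t'}^{t''}\int_{a_-}^{a_+}\lambda^2\dd a\dd t$. Minimality gives
\[
\iint V^2\dd b\dd t+Q+\int\nu\dd t\le\iint u^2\dd b\dd t+k\tau+C\kappa\tau .
\]
Apply \eqref{eq:cont} to both flows with $g=u(b)\chi_{(a_-,a_+)}(a)$, cut off for large $|b|$. The two flows agree at $t'$ and $t''$, so
\[
\Big|\iint u(V-u)\dd b\dd t\Big|\le C\|u\|_\infty\big(\sqrt{\kappa Q\tau}+\kappa\tau\big).
\]
The claim follows from $V^2-u^2=(V-u)^2+2u(V-u)$ and Young's inequality.

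(ii) The set is closed because $A$ is continuous in $t$. Suppose that $\nu(t')=\nu(t'')=1$ and $\nu\ge2$ in between. By (i) and the bound on $\int V\dd b$, we have $|u|\le C+C\sqrt\kappa(1+|u|)$, so $|u|\le C$. Then (i) gives $1\le C\kappa$, which is false for small $\kappa$. If $\nu(t')=1$ and $\nu\ge2$ on $(t',L]$, we compare with a single tread at rest and reach the same contradiction.
\end{proof}

\begin{proposition}\label{prop:away}
Fix a tread of the limit $A$. Let $S$ be a compact interval of times at which it is present, not containing the time at which it splits. For large $n$ and all $t\in S$, the flow $A^n$ has two walls with exactly one tread between them. The walls have speed at most $C\kappa_n$ and converge uniformly to the endpoints of the given tread.
\end{proposition}
\begin{proof}
Let $\hat b$ be the position of any riser of $A$. On a compact time interval on which it is present, its height is bounded below. By Proposition \ref{prop:limit} and Lemma \ref{lem:collapse}, Lemma \ref{lem:wall} applies to $A^n$ for large $n$, with $\rho=1$ and $X_\pm=A(\cdot,\hat b\pm)$. This yields a wall of $A^n$ that converges to $\hat b$ and obeys \eqref{eq:speed}.

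Now cover a neighborhood of $S$ by finitely many short overlapping intervals. On each of them, the walls at the two ends of the tread define a chamber. Since the number of treads converges in $L^1$, we have $\nu=1$ outside a set of times of measure $o(1)$. Lemma \ref{lem:chamber}(ii) then gives $\nu=1$ on all of $S$.
\end{proof}

\subsection{Tips}
Near a birth the new riser is too low for the argument above. We repeat that argument at every dyadic distance from the birth.

\begin{proposition}\label{prop:tip}
Let a tread of $A$ split at time $\tau$. There are $r>0$ and $t_n\to\tau$ such that, for large $n$, the following holds between the walls of $A^n$ at the two ends of this tread. There is one tread for $t\in[t_n,\tau+3r]$, and there are exactly two for $t\in[\tau-3r,t_n)$. The riser between these two has speed at most $C\kappa_n$ and converges uniformly to the midpoint of the given tread.
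\end{proposition}
\begin{proof}
{\em Step 1: Setup.} For small $r$, the two walls define a chamber on $[\tau-4r,\tau+4r]$. Apply Proposition \ref{prop:away} to the tread and to its two halves, and then Lemma \ref{lem:chamber}(ii). We obtain $t_n\to\tau$ such that $\nu=1$ on $[t_n,\tau+3r]$ and $\nu\ge2$ for $t<t_n$. We also obtain, for $\rho=r$ and large $n$, the statement
\begin{equation}\label{eq:H}
\nu=2\text{ on }[\tau-3r,\,t_n-\rho],\quad\text{and the inner riser has speed at most }\kappa_n^{3/4}.
\end{equation}
We show that \eqref{eq:H} for some $\rho\le r$ implies \eqref{eq:H} for $\rho/2$, with the better bound $C\kappa_n$ on the speed. The constant $C$, the terms $o(1)$ and the required size of $n$ will not depend on $\rho$. The proposition then follows by induction.

{\em Step 2: Closeness at scale $\rho$.} Let $u_-^*>u_+^*$ be the velocities of the left and right halves in the limit. By \eqref{eq:H}, the inner riser stays within $o(1)$ of the midpoint. By \eqref{eq:mom}, the velocities of the two treads vary by $O(\sqrt{\kappa_n})$ on $[\tau-3r,t_n-\rho]$. By weak convergence they equal $u_\pm^*+o(1)$ there.

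Apply Lemma \ref{lem:chamber}(i) with $t'=t_n-2\rho$, $t''=t_n$ and $k=2$. The part of the integral over $(t_n-2\rho,t_n-\rho)$ shows that $u_\pm=u_\pm^*+o(1)$. In particular $u$ is bounded, and
\begin{equation}\label{eq:chord}
\int_{t_n-2\rho}^{t_n}\Big(\int_{B_-}^{B_+}(V^n-u)^2\dd b+\frac1{2\kappa_n}\int_{a_-}^{a_+}(\lambda^n)^2\dd a+\nu-2\Big)\dd t\le C\kappa_n\rho .
\end{equation}
Let $U$ be the middle half of the limit tread, and let $X_\pm$ be the two chords. By \eqref{eq:marg} and \eqref{eq:chord}, for $t\in[t_n-2\rho,t_n]$,
\[
\int_U|A^n(t,b)-X_{\mathrm{sgn}(b-b_*)}(t)|\dd b\le C\sqrt{\kappa_n}\,\rho .
\]
Moreover $X_+-X_-\ge c\rho$ for $t\le t_n-\rho/4$.

{\em Step 3: Control at scale $\rho$.} Let $S:=(t_n-2\rho,t_n+\rho)$. By \eqref{eq:chord}, and since the single tread has bounded velocity for $t>t_n$, we have $K_U\le C\rho$ on $S$. Let $W$ be the middle half of $U$ and $J\subset W$. Choose $\varphi$ as in the proof of Lemma \ref{lem:collapse}, now supported in $U$ and with $\varphi(b_*)=0$. On $S$, deform by $\Phi=\id+\varphi$ and $\Psi=\id$. This does not change the states at the two ends of $S$. As in \eqref{eq:collapse},
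\[
K_J+\int_S(N_J-2)_+\dd t\le C|J|K_U\le C\rho|J| .
\]
Hence the oscillation of $Z$ in time is at most $C\rho$ on $S\times W$. At regular times in $(t_n,t_n+\rho)$, $Z$ is constant on $W$. So $\Lambda=C\rho$ controls $S\times W$.

{\em Step 4: Conclusion.} By Steps 2 and 3, Lemma \ref{lem:wall} applies for every $t^*\in[t_n-3\rho/2,\,t_n-\rho/4]$, with $\hat b=b_*$ and a constant $C_0$ independent of $\rho$ and $n$. It provides an inner wall with speed at most $C\kappa_n$. For $t\le t_n-\rho$ this wall is the riser in \eqref{eq:H}.

On time intervals of length $c\rho$, with $c$ small and fixed, the inner wall divides the chamber into two chambers with uniform constants. By \eqref{eq:chord}, each of them contains a single tread outside a set of times of measure $C\kappa_n\rho$. Using Lemma \ref{lem:chamber}(ii) on overlapping intervals, we conclude that each contains a single tread for all $t\in[t_n-\rho,\,t_n-\rho/2]$. This is \eqref{eq:H} for $\rho/2$.
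\end{proof}

\section{The pattern and its energy}\label{sec:back}
Consider a minimizer as in Theorem \ref{th:flow}, where we may assume $M\ge100$. By (c), each riser has a limit $B_i(0)$ as $t\to0$, and
\begin{equation}\label{eq:straight}
|B_i(t)-B_i(0)|\le\tfrac32M\kappa\,t^{2/3}.
\end{equation}
By (b), the right side is at most $\frac32M\kappa$ times the length of any tread at time $t$.

\begin{proof}[Proof of Theorem \ref{th:main}]
We apply Theorem \ref{th:flow} with a sufficiently small multiple of $\delta$. Its assumptions hold if $\theta_0$ is small. By \eqref{eq:change}, a riser at $B_i$ with lower end $A_i$ and height $j_i$ corresponds to a needle with
\[
f=\frac{\theta A_i+(1-\theta)B_i}h,\qquad w=\frac{\theta j_i}h .
\]
A tread of length $m$ corresponds to a gap of width $g=(1-\theta)m/h$, and $\ell_*(g)=(1-\theta)m^{3/2}/4$.

Now (i) follows from (a). By \eqref{eq:straight}, a tread that never splits would keep a positive length as $t\to0$, which contradicts (b). Two risers cannot be born in the same tread at the same time, since both would start near its midpoint and violate the lower bound in (b). The rest of (ii), and (iii), restate (b). Finally (iv) follows from (c) and \eqref{eq:j}, because $|V|\le6t^{-1/3}$ and $\theta/h\le C(\theta\eps)^{1/3}$.
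\end{proof}

\begin{proof}[Proof of Theorem \ref{th:energy}]
Let
\[
e(h):=\min_{N\in\N}\big(c_*h^{3/2}N^{-1/2}+N\big)=3(c_*/2)^{2/3}h\,\big(1+O(h^{-2})\big).
\]
For large $h$, the optimal $N$ satisfies $(h/N)^{3/2}\le4$. Placing $N$ equal trees side by side then gives $\min E\le e(h)$.

For the lower bound, apply Theorem \ref{th:flow} with $\delta=10^{-2}$ to a minimizer $A$. Move each riser to the fixed position $B_i(0)$, keeping the levels of all treads. By \eqref{eq:straight}, this changes the length of every tread by a factor $1\pm3M\kappa$. The result is a pure flow with the same number of treads and with energy at most $(1+3M\kappa)E(A)$. Let $m_1,\dots,m_N$ be the lengths of its treads at $t=1$. All its risers persist. By Theorem \ref{th:gol} and Jensen's inequality, its energy is therefore at least $\sum_i(c_*m_i^{3/2}+1)\ge e(h)$. Hence
\[
(1-3M\kappa)\,e(h)\le\min E\le e(h).
\]
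The theorem follows from \eqref{eq:IE}, since $6\eps(c_*/2)^{2/3}h=3(c_*\theta\eps)^{2/3}(1-\theta)^{1/3}$.
\end{proof}

\end{document}
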